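\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\tr}{\mathrm{tr}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}
\title{Enoki surfaces and the pluriclosed flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the large time behavior of the pluriclosed flow, for arbitrary initial data, on Enoki surfaces. These are the generic minimal Class VII surfaces with $b_2>0$ that contain a global spherical shell. At scale $t^2$ the metrics converge to the current of integration along the cycle of rational curves. At scale $t$ the complement of the cycle collapses onto an elliptic curve, and the time averages converge to a flat metric on it.
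\end{abstract}

\maketitle

\section{Introduction}

The pluriclosed flow of Streets-Tian \cite{ST1} and the Chern-Ricci flow \cite{G,TW} are two extensions of the K\"ahler-Ricci flow to Hermitian metrics. A central motivation for both is the hope that their limits will display the complex geometry of Class VII surfaces. For Inoue surfaces, which have $b_2=0$, this is what happens. Fang-Tosatti-Weinkove-Zheng \cite{FTWZ} and Angella-Tosatti \cite{AT} showed, for large classes of initial metrics, that the Chern-Ricci flow collapses the leaves of a holomorphic foliation and converges after normalization to a canonical transverse metric.

The case of real interest is $b_2>0$ (see \cite[Section 4]{FTWZ}). On a minimal surface of this kind the Chern-Ricci flow stops at a finite time, but the pluriclosed flow is conjectured to exist forever \cite{ST2}, and its limit is expected to detect the curves on the surface \cite{ST2,S2}. Long time existence is known on standard Hopf surfaces and on minimal non-K\"ahler surfaces of nonnegative Kodaira dimension \cite{GJS}, and on further fibrations and quotients of Lie groups \cite{FSV}. The existence conjecture was recently proved on K\"ahler manifolds \cite{S4}. We know of no result in the literature that identifies the limit of either flow on a compact Class VII surface with $b_2>0$.

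In this paper we identify the limit on Enoki surfaces \cite{E}. Among the minimal surfaces with $b_2>0$ and a global spherical shell, these are the ones whose defining blow-ups are in general position \cite{D}. (A proof that such a shell always exists when $b_2>0$ has been announced in \cite{O}. We do not use it.) An Enoki surface $S$ with $b_2(S)=n$ contains a cycle $D$ of $n$ rational curves, and its complement is an affine line bundle
$$\pi:X=S\setminus D\to E=\mathbb{C}^*/(w\sim\alpha w),\qquad 0<|\alpha|<1.$$
We call the fibers of $\pi$ the \emph{leaves}, and we put
$$a=-\log|\alpha|,\qquad \omega_E=\frac{\sqrt{-1}}{2}\frac{dw\wedge d\ov w}{|w|^2},\qquad \omega_\infty=\frac{2n}{a}\,\omega_E .$$
Thus $\omega_\infty$ is the flat metric of area $4\pi n$ on $E$. We use the same symbols for the pullbacks to $X$.

We consider the pluriclosed flow
\begin{equation}\label{PCF}
\frac{\partial}{\partial t}\omega=-2\rho_B(\omega)^{1,1},\qquad \omega|_{t=0}=\omega_0,
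\end{equation}
where $\partial\ov\partial\omega_0=0$ and $\rho_B$ is the Ricci form of the Bismut connection. For K\"ahler metrics this reads $\partial_tg=-2\mathrm{Ric}$. The area $A=\int_D\omega_0$ is preserved by the flow. Our main result is the following.

\begin{theorem}\label{main}
Let $S$ be an Enoki surface and let $\omega_0$ be any pluriclosed metric on $S$. Then the solution $\omega(t)$ of \eqref{PCF} exists for all time, and as $t\to\infty$:
\begin{enumerate}
\item[(i)] $\displaystyle \frac{2}{t^2}\int_0^t\omega(s)\,ds\to\omega_\infty$ in $L^1_{\rm loc}(S\setminus D)$;
\item[(ii)] $\displaystyle \frac{\omega(t)}{t^2}\to\frac{16\pi^2n}{A}\,[D]$ as currents on $S$;
\item[(iii)] $\displaystyle \frac1{t^2}\log\frac{\omega(t)^2}{\omega_0^2}\to-\frac{16\pi^2na}{A^2}$ in $L^1_{\rm loc}(S\setminus D)$.
\end{enumerate}
Moreover the total volume is $o(t^2)$.
\end{theorem}

So the flow finds the cycle, the fibration of its complement and the elliptic curve, and the limits depend on $\omega_0$ only through the number $A$. Part (i) is the counterpart for $b_2>0$ of the convergence in \cite{FTWZ}. Angella-Corr\^ea \cite{AC} obtained the same flat limit for some special solutions of the Chern-Ricci flow on the open surface $X$.

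We do not know whether the time average in (i) can be removed. Without it we prove:

\begin{theorem}\label{main2}
In the same setting, $\omega(t)/t$ has bounded mass on compact subsets of $X$ for $t\ge1$. Each of its weak limits as $t\to\infty$ is the pullback of a measure of total mass $4\pi n$ on $E$. The area of a leaf inside a fixed compact subset of $X$ is $O(\sqrt t)$.
\end{theorem}

In contrast with the explicit solutions on Hopf and Inoue surfaces, the curvature blows up, and it does so at almost every point.

\begin{corollary}\label{cor}
The Riemannian scalar curvature $R$ of $\omega(t)$ satisfies
$$\limsup_{t\to\infty}\frac{R(x,t)}{t}\ge\frac{32\pi^2na}{A^2}\quad\text{for almost every }x\in S.$$
\end{corollary}

The proof is built on one function $P$. We show that Streets's monotonicity formula for the generalized scalar curvature \cite{S3} makes $P$ increasing in time at every point, and that $\partial_tP$ controls the part of $\partial_t\omega$ that does not come from a potential. The leaves collapse exponentially where $P$ is large. This forces $P$ to be almost harmonic along them, and hence large on a region that reaches close to $D$. The torsion of the initial metric then gives a lower bound for the mass $\int_S\omega(t)\wedge\omega_0$, while the Cauchy-Schwarz inequality gives an upper bound. The two bounds are compatible only in the case of equality, and this determines all the limits.

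Section \ref{secE} describes Enoki surfaces and Section \ref{secP} contains the pointwise estimates. Long time existence is proved in Section \ref{secL}, Theorem \ref{main2} in Section \ref{secC}, and the rest of Theorem \ref{main} together with Corollary \ref{cor} in Section \ref{secM}. Section \ref{secQ} lists some open problems.

\section{The Enoki surfaces}\label{secE}

We write $d^c=Jd=\sqrt{-1}(\ov\partial-\partial)$. The letter $C$ denotes positive constants depending only on $S$ and $\omega_0$, unless we say otherwise.

We recall the construction in \cite{E}. Fix an $n$-periodic sequence $(c_j)_{j\in\mathbb{Z}}$ of complex numbers. On $\mathbb{C}^*\times\mathbb{C}$, with coordinates $(w,z)$, define
$$w_j=\alpha^{\lfloor j/n\rfloor}w,\qquad z_0=z,\qquad z_{j+1}=w_jz_j+c_j\quad(j\in\mathbb{Z}),$$
and let $F=(w_n,z_n)$. The surface $\tilde S$ is obtained by adding a chain of rational curves $\tilde D=\bigcup_jD_j$, which is the divisor of $w$. The pair $(1/z_j,w_jz_j)$ gives coordinates near $D_j\cap D_{j+1}$. The pair $(z_j,w)$ gives coordinates near the points of $D_j$ other than the two nodes $z_j=c_{j-1},\infty$. The map $F$ extends to $\tilde S$, with $F(D_{j+n})=D_j$, and $S=\tilde S/\langle F\rangle$. The surface $S$ is minimal, $c_1^2(S)=-n$, the bundle $K_S$ has degree zero on each component of $D$, and $H^1(S,\mathbb{C})\to H^1(D,\mathbb{C})$ is an isomorphism.

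Put $y=-\log|w|$, so that $y\circ F=y+a$ and $\omega_E=dy\wedge d^cy$. Fix a smooth function $u$ on $\tilde S$ with $u\circ F=u-a$ and $\rho:=y+u\ge1$. Then $\rho$ is a function on $X$ with a logarithmic pole along $D$, and
\begin{equation}\label{flux}
dd^c\rho=dd^cu-2\pi[D],\qquad \int_Sdd^cu\wedge\omega_0=2\pi A .
\end{equation}
Let $\varrho=-dd^c\log\det g_0\in4\pi c_1(S)$. The function
$$\psi=\log\Big|\frac{dz\wedge dw}{w}\Big|^2_{g_0}+\frac na\,y(y-a)+\mathrm{const}$$
is $F$-invariant, and on $X$ it satisfies
\begin{equation}\label{psi}
\varrho=dd^c\psi-\omega_\infty .
\end{equation}
It is bounded below by Lemma \ref{geom}, and we choose the constant so that $\psi\ge0$.

We identify $X$ with the fundamental domain $X_0=\{1\le y<1+a\}$, so that each leaf $L$ is a copy of the $z$-plane. On $X_0$ we put
$$r=\log(1+|z|^2),\qquad dm_L=\frac{\sqrt{-1}\,dz\wedge d\ov z}{2(1+|z|^2)},\qquad dm=dm_L\wedge\omega_E .$$
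Note that the disc $\{r\le s\}$ has $m_L$-measure $\pi s$.

To compare these objects with smooth ones on $S$, let
$$S_i=\{ia/n\le u\le(i+1)a/n\},\qquad \kappa_j=\frac{dz_j\wedge dw}{z_jw}.$$
On $S_i$ we have $\log|w_j|=-\rho-(j-i)a/n+O(1)$. By periodicity and the description of the charts, there is an integer $j_0$ with the following properties on every $S_i$. First, $z_{i+j_0}$ is holomorphic, and $|w_j|\le1$ for $j\ge i+j_0$. Second, where $\rho\ge C$, the form $\kappa_{i-j_0}$ generates $K_S(D)$ and $C^{-1}e^\rho\le|z_{i-j_0}|\le e^{C\rho}$.

Now $z_j=(z_{j+1}-c_j)/w_j$ and $\kappa_j=\kappa_{j+1}z_{j+1}/(z_{j+1}-c_j)$. Consider a point of $S_i$ where $\rho\ge C$ and $|w_l|\le1/e$, for some $l\le i-j_0$. There $|z_j|\ge2|z_{j+1}|$ for $l\le j<i-j_0$, and therefore
\begin{equation}\label{rec}
\kappa_l=(1+O(e^{-\rho}))\kappa_{i-j_0},\qquad \log|z_l|=\log|z_{i-j_0}|-\sum_{j=l}^{i-j_0-1}\log|w_j|+O(1).
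\end{equation}

\begin{lemma}\label{geom}
On $X_0$ we have $C^{-1}\rho^2\le1+r\le C\rho^2$, $\psi=r+2\rho+O(1)$ and $\omega_0^2\le C\,dm$. For every leaf $L$ and $s\ge0$, the $\omega_0$-area of $L\cap\{r\le s\}$ is at most $C\sqrt{1+s}$.
\end{lemma}
\begin{proof}
On $X_0\cap S_i$ we have $i=n\rho/a+O(1)$. The first three claims follow from \eqref{rec} with $l=0$, since $|\kappa_{i-j_0}|_{g_0}$ is comparable to $e^\rho$. The level sets of the holomorphic function $w$ have uniformly bounded area in each $S_i$, and $L\cap\{r\le s\}$ meets at most $C\sqrt{1+s}$ of the sets $S_i$.
\end{proof}

\begin{lemma}\label{weight}
For each $l\ge1$ there is a continuous function $\Psi_l$ on $\{|u|\le l\}$ with $-Cl^2\le\Psi_l\le C$, which is locally a maximum of functions $\log|\nu|^2_{g_0}$ with $\nu$ a holomorphic $2$-form.
\end{lemma}
\begin{proof}
Take an integer $k\le Cl$ with $k\ge|i|+j_0$ for all $S_i$ that meet $\{|u|\le l\}$. Since $dz_{j+1}\wedge dw=w_j\,dz_j\wedge dw$, the form $\nu_1=dz_k\wedge dw_k$ is holomorphic on this set and $-Cl(l+\rho)\le\log|\nu_1|_{g_0}\le C$. By \eqref{rec}, where $\rho\ge C'l$ the form $\nu_2=w\kappa_{-k}$ is holomorphic and $\log|\nu_2|_{g_0}=O(l)$. Let $\Psi_l=\log|\nu_1|^2$ where $\rho\le C'l$, and let $\Psi_l=\max(\log|\nu_1|^2,\log|\nu_2|^2-C''l^2)$ elsewhere, with $C''$ large.
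\end{proof}

The next lemma is the source of the sharp constants.

\begin{lemma}\label{residue}
There is a smooth section $b_0$ of $K_S(D)$ such that $\Omega_0=\omega_0+b_0+\ov b_0$ is closed on $X$. On $X_0$, as $r\to\infty$,
$$2b_0\wedge\ov b_0=(c+o(1))\,dm,\quad\text{with a constant }c\ge\frac{A^2}{2\pi^2a^2}.$$
\end{lemma}
\begin{proof}
The map $H^1(S,\mathcal{O})\to H^1(D,\mathcal{O}_D)$ is an isomorphism, because both groups are isomorphic to the corresponding $H^1(\cdot,\mathbb{C})$. By Serre duality $H^1(S,K_S)\to H^1(S,K_S(D))$ is zero, so we can solve $\ov\partial b_0=-\partial\omega_0$. The restriction of $b_0$ to $D$ is a holomorphic section of $K_S(D)|_D$, and this bundle is trivialized by the $\kappa_j$. Hence there is $\tau\in\mathbb{C}$ with $b_0=(\tau+O(e^{-\rho}))\kappa_{i-j_0}$ on $S_i$. By \eqref{rec} the asserted expansion holds with $c=8|\tau|^2$.

Let $\Sigma$ be a generic level set of $u$. It meets $\tilde D$ in a cycle homologous to one circle $\{|z_j|=\mathrm{const}\}$. Since $d^c\omega_0=-2d(\mathrm{Im}\,b_0)$ on $X$, Stokes' theorem gives $|\int_\Sigma d^c\omega_0|=8\pi^2|\mathrm{Im}\,\tau|$. On the other hand \eqref{flux} gives
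$$2\pi A=\Big|\int_Sdu\wedge d^c\omega_0\Big|=a\Big|\int_\Sigma d^c\omega_0\Big|.$$
So $|\tau|\ge A/(4\pi a)$.
\end{proof}

\section{Pointwise estimates}\label{secP}

Let $\omega=\omega(t)$ solve \eqref{PCF} on its maximal interval $[0,T)$. Let $\theta$ be the Lee form, $d\omega=\theta\wedge\omega$, which is divergence free. Put
$$\tr_\omega\chi=\frac{2\chi\wedge\omega}{\omega^2},\qquad \Delta=\tr_\omega dd^c,\qquad \Box=\partial_t-\Delta,\qquad \ell=\log\frac{\omega^2}{\omega_0^2}.$$
For a real $1$-form $\xi$ we have $\tr_\omega(dJ\xi)=\mathrm{div}\,\xi-\langle\theta,\xi\rangle$. Since $2\rho_B=\varrho-dd^c\ell+2dJ\theta$, taking the trace of \eqref{PCF} gives $\Box\ell=2|\theta|^2-\tr_\omega\varrho$. Define a $(2,0)$-form $\beta$ by $\dot\beta=-2\rho_B^{2,0}$ and $\beta(0)=0$. Then
$$b=b_0+\beta,\qquad\Omega=\omega+b+\ov b$$
satisfy $d\Omega=0$ on $X$. We normalize $|b|$ so that $\Omega^2=(1+|b|^2)\omega^2$.

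We use two known descriptions of the flow.

\smallskip
(a) \cite{ST2} After pullback by the diffeomorphisms generated by $\theta^\sharp$, the pair $g$, $H=-d^c\omega$ solves the generalized Ricci flow, so that $\partial_tg=-2\mathrm{Ric}+\frac12H^2$, and $\Box$ becomes the Riemannian heat operator. Here $|H|^2=6|\theta|^2$. In particular
\begin{equation}\label{elldot}
\dot\ell=-R+\tfrac32|\theta|^2 .
\end{equation}

(b) \cite{S1,JS,GJS} The pair $(\omega,\beta)$ defines a Hermitian metric $G$, with determinant independent of $t$, on a fixed holomorphic extension $Q$ of $T^{1,0}S$ by $\Lambda^{1,0}S$. It induces $g$ on $\Lambda^{1,0}S$ and on $T^{1,0}S$. It evolves by Donaldson's heat flow with respect to $\omega(t)$, so that $\Box\log|e|_G^2\le0$ for local holomorphic sections $e$ of exterior powers of $Q$, and $\Box\log\tr_{G_0}G\le C\,\tr_\omega\omega_0$. The flow extends past a finite time as long as $G$ stays uniformly equivalent to $G_0$. Over $X$ the form $b_0$ defines a holomorphic splitting $T^{1,0}X\to Q$, along which $G$ pulls back to $(1+|b|^2)g$.

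\smallskip
Following \cite{S3}, let $\vp\ge0$ solve $\Box\vp=|\theta|^2$ with $\vp(0)=0$. For a constant $C_0$ to be chosen, set
$$W=\theta-d\vp,\qquad P=2\vp-\ell+C_0t .$$

\begin{lemma}\label{P}
We have $P(0)=0$, $\Box P=\tr_\omega\varrho+C_0$ and
\begin{equation}\label{evol}
\partial_t(\omega+\beta+\ov\beta)=-\varrho-dd^cP-2\,dJW .
\end{equation}
If $C_0$ is large, then $\dot P\ge1+|W|^2$ on $S\times[0,T)$.
\end{lemma}
\begin{proof}
The identities follow from the definitions. Let $\Delta_g=\Delta+\langle\theta,d\,\cdot\,\rangle$ be the Riemannian Laplacian, and put
$$\mathcal{R}=R-\tfrac1{12}|H|^2+2\Delta_g\vp-|d\vp|^2+C_0,$$
$$\mathrm{Rc}=\mathrm{Ric}-\tfrac14H^2+\nabla^2\vp-\tfrac12(d^*H+i_{\nabla\vp}H).$$
By \cite[Proposition 1.1]{S3}, $\Box\mathcal{R}=2|\mathrm{Rc}|^2$. So $\mathcal{R}\ge1$ for all time if $C_0$ is large. Substituting \eqref{elldot} and $\Delta_g\vp=\dot\vp-|\theta|^2+\langle\theta,d\vp\rangle$, we find that $\mathcal{R}=\dot P-|W|^2$.
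\end{proof}

Let $q$ solve $\Box q=\tr_\omega dd^cu$ on $S$, with $q(0)=0$. Then $v=u+q$ solves $\Box v=0$ on $\tilde S$. The next argument is modeled on Perelman's scalar curvature estimate \cite{SeT}.

\begin{lemma}\label{drift}
We have $|dv|\le C$ and $|\dot q|\le C\dot P^{1/2}$. In particular $|q|\le C\sqrt{tP}$.
\end{lemma}
\begin{proof}
Put $h=\Delta_gv-\langle d\vp,dv\rangle$ and $Y=\nabla^2v-\frac12i_{\nabla v}H$. These descend to $S$. In the gauge of (a), the identity $\mathrm{div}H^2=\frac16d|H|^2-\langle d^*H,H\rangle$ and the Bochner formula give
\begin{align*}
\Box\Delta_gv&=\langle2\mathrm{Ric}-\tfrac12H^2,\nabla^2v\rangle+\tfrac16\langle d|H|^2,dv\rangle+\tfrac12\langle d^*H,i_{\nabla v}H\rangle,\\
\Box\langle d\vp,dv\rangle&=\tfrac16\langle d|H|^2,dv\rangle-2\langle\nabla^2\vp,\nabla^2v\rangle-\tfrac12\langle i_{\nabla\vp}H,i_{\nabla v}H\rangle .
\end{align*}
Thus $\Box h=2\langle\mathrm{Rc},Y\rangle$, and similarly $\Box|dv|^2=-2|Y|^2$. Hence $|dv|\le C$, and for $0<\ve\le1$ the functions $\pm h-\frac\ve2\mathcal{R}+\frac1{2\ve}|dv|^2$ are subsolutions. It follows that $|h|\le\ve\mathcal{R}+C/\ve$, and so $|h|\le C\mathcal{R}^{1/2}$. Finally $\dot q=h-\langle W,dv\rangle$ and $\dot P=\mathcal{R}+|W|^2$.
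\end{proof}

\begin{lemma}\label{collapse}
We have $\vp\le C(\rho+\sqrt{tP})$ on $X$. There is a constant $C_1$ such that, at the points of $X_0$ where $P\ge C_1(t+\rho)$,
$$\Omega^2+\omega\wedge\omega_E\le Ce^{-P/4}\,dm .$$
In particular $\omega|_L\le Ce^{-P/4}dm_L$ at such points.
\end{lemma}
\begin{proof}
The function $p=\rho+q=y+v$ satisfies $\Box p=0$ on $X$ and tends to $+\infty$ along $D$, so $p\ge1$. By (b), $\log|dw/w|^2_g$ is a subsolution on $X$. So is the local function $2\log(1+|b|^2)+\log\det g$, which is the logarithm of the squared norm of a holomorphic section of $\Lambda^2Q$. Since $\Box\log\det g=2\Box\vp$, the function $\vp+\log(1+|b|^2)$ is a subsolution too. Subtract $(2+\ve)p$, apply the maximum principle and let $\ve\to0$. This gives
$$\log|dw/w|_g^2\le2p+C,\qquad\vp+\log(1+|b|^2)\le2p+C .$$
Therefore $\Omega^2+\omega\wedge\omega_E\le Ce^{6p-P+C_0t}\omega_0^2$. The lemma now follows from $p\le\rho+C\sqrt{tP}$ and Lemma \ref{geom}.
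\end{proof}

\section{Long time existence}\label{secL}

In this section we suppose that $T<\infty$ and derive a contradiction. Constants may depend on $T$.

\begin{lemma}\label{Pbound}
The functions $P$ and $q$ are bounded on $S\times[0,T)$.
\end{lemma}
\begin{proof}
Fix $t_1<T$, and let $P_1=1+\sup P$ and $N=1+\sup|q|$, with the suprema over $S\times[0,t_1]$. For a holomorphic $2$-form $\nu$ we have $\Box(P+\log|\nu|^2_{g_0})=C_0$ away from its zeros. Also $\Box v^2\ge-C$. So, for $l>N$, the function
$$P+\Psi_l-C_0t-(P_1+C)\frac{v^2+Ct}{(l-N)^2}$$
is locally a maximum of subsolutions on $\{|u|\le l\}\times[0,t_1]$. It is at most $C$ on the parabolic boundary, and hence everywhere. Take $l$ to be a large fixed multiple of $N$ and evaluate on $\{|u|\le a\}$. We obtain $P_1\le CN^2+P_1/2$.

On the other hand, Lemma \ref{drift} gives $N\le C(t_0)+C\sqrt{(T-t_0)P_1}$ for any $t_0<T$, with $C$ independent of $t_0$. Choosing $t_0$ close to $T$ bounds $P_1$ and $N$.
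\end{proof}

Let $f$ solve $\Box f=\tr_\omega\omega_0$ with $f(0)=0$. By (b), $\log\tr_{G_0}G\le C(1+f)$, so it is enough to bound $f$. Suppose that $f(x_1,t_1)=M$ is the maximum of $f$ on $S\times[0,t_1]$, and that $M$ is large. On this time interval $e^{-CM}g_0\le g\le e^{CM}g_0$, and so $\vp\le CM$.

Take a unit coordinate ball with coordinate $x$ centered at $x_1$, and apply the parabolic Alexandrov-Bakelman-Pucci estimate \cite{T} to $f-M+1-2|x|^2$. It gives a time $t_2\le t_1$ at which $\{f>M-1\}$ has $\omega_0$-volume at least $e^{-CM}$. Note that $t_2\to T$ as $M\to\infty$.

Choose a smooth probability measure $\mu_{t_2}$ supported in this set, with density at most $e^{CM}$. Let $\mu_t=K\,dV_{g(t)}$, for $t\le t_2$, solve the conjugate heat equation. Then, with $V=\theta+d\log K$,
\begin{equation}\label{conj}
\frac d{dt}\int h\,d\mu_t=\int\Box h\,d\mu_t,\qquad\int\tr_\omega(dJ\xi)\,d\mu_t=-\int\langle\xi,V\rangle\,d\mu_t
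\end{equation}
for all functions $h$ and $1$-forms $\xi$. We write $\iint$ for integration against $d\mu_t\,dt$ over $S\times[0,t_2]$. The first identity gives
\begin{equation}\label{M}
M-1\le\iint\tr_\omega\omega_0\le M .
\end{equation}

\begin{lemma}\label{fisher}
$\mathcal{I}:=\iint|V|^2\le CM$.
\end{lemma}
\begin{proof}
Let $\mathcal{N}(t)=\int(\log K+\vp)\,d\mu_t$, so that $\mathcal{N}(0)\ge-C$ and $\mathcal{N}(t_2)\le CM$. We have
$$\int\partial_t(\log K+\ell)\,d\mu_t=0,\qquad d(\log K+\vp)=V-W .$$
Since $\theta$ is divergence free, also $\int\dot\vp\,d\mu_t=\int\langle W,V\rangle d\mu_t$. Hence \eqref{conj} gives
$$\mathcal{N}'=\int\big(|V|^2-2\langle W,V\rangle+\dot P-C_0\big)d\mu_t\ge\int\big(\tfrac12|V|^2-\dot P-C_0\big)d\mu_t .$$
So $\mathcal{I}\le CM+2\iint\dot P$. Next, $\Box P^2=2P\,\Box P-2|dP|^2$ together with \eqref{M} gives $\iint|dP|^2\le CM$. Therefore
$$\iint\dot P=\int P\,d\mu_{t_2}-\iint\langle dP,V\rangle\le C+C\sqrt{M\mathcal{I}},$$
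and the lemma follows.
\end{proof}

\begin{proof}[Proof of long time existence]
Fix $t_0<T$, put $\delta=T-t_0$, and take $M$ so large that $t_2>t_0$. For $t_0\le s\le t_2$ let
$$e(s)=\int_s^{t_2}\!\!\int\tr_{\omega(t)}\omega(s)\,d\mu_t\,dt .$$
For fixed $s$ we have $\tr_{\omega(t)}(\varrho+dd^cP(s))=\Box(P-P(s))-C_0$. So \eqref{evol} and \eqref{conj} give
$$-e'(s)\le C+2\int_s^{t_2}\!\!\int|W(s)|_{g(t)}|V(t)|_{g(t)}\,d\mu_t\,dt .$$
Now $|W(s)|^2_{g(t)}\le\dot P(s)\,\tr_{\omega(t)}\omega(s)$, and $\int\dot P\,ds\le C$ at each point. Integrate in $s$ and apply the Cauchy-Schwarz inequality to get $\sup e\le C\delta+C(\mathcal{I}\,\delta\sup e)^{1/2}$. Thus $e(t_0)\le C\delta M$, with $C$ independent of $t_0$.

We now use Buchdahl's criterion \cite{B}: if a real $dd^c$-closed $(1,1)$-form $\chi$ has $\int\chi^2>0$, $\int\chi\wedge\omega_0>0$, and positive integral on each irreducible curve of negative self-intersection, then $\chi+dd^ch>0$ for some smooth $h$. Since $S$ is minimal, $K_S$ has nonnegative degree on such curves, so their areas do not decrease along the flow. By \eqref{flux} the criterion applies to $\chi=\omega(t_0)-\frac12\omega_0+\lambda\,dd^cu$ for large $\lambda=\lambda(t_0)$. Hence
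$$\tr_\omega\omega_0\le2\,\tr_\omega\omega(t_0)+2\,\Box(\lambda q-h).$$
We integrate over $[t_0,t_2]$ and use \eqref{M} and the bound on $q$. This gives $M\le C(t_0)+C\delta M$. For small $\delta$ this bounds $M$. So $f$ is bounded and the flow extends past $T$, a contradiction.
\end{proof}

\section{Collapsing along the leaves}\label{secC}

From now on $T=\infty$. The constants of Section \ref{secP} do not depend on time, and neither do those below. Put $U=P+\psi$. This function is increasing in $t$ and proper on $X$. By \eqref{psi} and \eqref{evol},
$$\dot\Omega=\omega_\infty-dd^cU-2\,dJW\quad\text{on }X .$$
For a $1$-form $\xi$ on a leaf $L$ write $|\xi|_L^2=\xi\wedge J\xi$, which does not involve the metric. Then $|W|_L^2\le\dot P\,\omega|_L$. If $h$ is Lipschitz and $h(U)$ has compact support in $L$, then
\begin{equation}\label{leaf}
\frac d{dt}\int_Lh(U)\,\omega=\int_Lh'(U)\Big(|dU+W|_L^2+\dot P\,\omega-|W|_L^2\Big).
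\end{equation}
The same holds on a disc in $L$, if $h(U)$ vanishes on its boundary. The expression in parentheses is nonnegative.

\begin{lemma}\label{mono}
For every leaf $L$ and all $s,t\ge0$,
$$\int_{L\cap\{r\le s\}}\omega\le C(1+t+s)^{1/2},\qquad\int_{\{r\le s\}}\Omega^2\le C(1+t+s)^{3/2}.$$
\end{lemma}
\begin{proof}
Let $\Lambda\ge1$, and let $h$ be nonincreasing, equal to $1$ on $[0,\Lambda]$ and to $0$ on $[2\Lambda,\infty)$. By \eqref{leaf} and Lemma \ref{geom}, $\int_Lh(U)\omega\le C\sqrt\Lambda$ at all times. Similarly, since $\Omega$ is closed,
$$\frac d{dt}\int_Xh(U)\Omega^2=2\int_Xh\,\omega\wedge\omega_\infty+\int_Xh'\Big(\dot P\,\Omega^2+|dU|^2\omega^2+4\,dU\wedge JW\wedge\Omega\Big).$$
The form $\Omega$ is self-dual, so $|4\,dU\wedge JW\wedge\Omega|\le2(1+|b|^2)^{1/2}|dU||W|\,\omega^2$. Hence the expression in parentheses is nonnegative. Using Lemma \ref{residue} at $t=0$, we get $\int_Xh(U)\Omega^2\le C(\Lambda+t\sqrt\Lambda)$.

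Now take $\Lambda$ to be a large multiple of $1+t+s$. At the points of $\{r\le s\}$ where $U>\Lambda$ we have $P\ge\Lambda/2\ge C_1(t+\rho)$. By Lemma \ref{collapse} these points contribute a bounded amount to both integrals.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
The last claim is contained in Lemma \ref{mono}, which also gives $\|b\|_{L^2}=O(t^{3/4})$ on compact subsets of $X$.

Choose a smooth section of $\pi$, so that $X$ becomes a smooth line bundle, and a unitary connection on it. The associated Thom form is a closed compactly supported form $\Gamma=f_1\Theta'+f_2\,\omega_E$ with integral one on each leaf. Here $\Theta'$ is the vertical area form, and $f_1\ge0$ can be taken positive on any given compact set. On the support of $\Gamma$ we have $\Gamma^{1,1}\ge C^{-1}f_1\omega_0-C\omega_E$. Since $\dot\Omega-\omega_\infty$ is exact on $X$,
$$\int_X\Omega\wedge\Gamma=4\pi nt+O(1).$$
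With Lemma \ref{mono} this gives $\int f_1\,\omega\wedge\omega_0=O(t)$.

Let $\Xi$ be a weak limit of $\omega(t)/t$. It is positive, and it is closed because $d\Omega=0$ and $b/t\to0$. It satisfies $\Xi\wedge\omega_E=0$ by Lemma \ref{mono}. So $\Xi$ is the pullback of a measure on $E$, whose mass is $\int\Xi\wedge\Gamma=4\pi n$.
\end{proof}

Next we show that if $P$ is large near the center of a leaf, then shortly afterwards the leaf has collapsed on a very large annulus.

\begin{lemma}\label{spread}
Let $0<\ve<1/10$ and $N\ge1$. There is $C_{\ve,N}$ with the following property. Let $t,s\ge0$ and $0<\delta\le1$. Let $\mu$ be a probability measure on a leaf $L$, supported in $\{r\le s\}$, with Lebesgue density at most $N$. Suppose that
$$\Lambda:=\int_LP(t)\,d\mu\ge C_{\ve,N}\big(1+t+s+\delta^{-1}\big).$$
Then the set of points of $L$ where $\ve\Lambda\le r\le\Lambda$ and $P(t+\delta)\ge\ve\Lambda$ has $m_L$-measure at least $(1-6\ve)\pi\Lambda$.
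\end{lemma}
\begin{proof}
Constants in this proof may depend on $\ve$ and $N$. On the disc $L'=\{r\le(1-4\ve)\Lambda\}$ we have $\psi\le(1-3\ve)\Lambda$. Let $Z$ be the subset of $L'\times[t,t+\delta]$ where $U\ge(1-2\ve)\Lambda$. On $Z$ we have $P\ge\ve\Lambda$, and Lemma \ref{collapse} applies. Integrating $\dot Pe^{-P/4}$ in time at each point, we get
\begin{equation}\label{small}
\int_Z|W|_L^2\,dt\le\int_Z\dot P\,\omega\,dt\le C\Lambda e^{-\ve\Lambda/4}.
\end{equation}

We first claim that each circle $\{r=\sigma\}$ with $\ve\Lambda\le\sigma\le(1-4\ve)\Lambda$ contains a point where $U(t+\delta/2)>(1-\ve)\Lambda$. If not, then by monotonicity $f=(U-(1-\ve)\Lambda)_+$ vanishes on this circle during $[t,t+\delta/2]$. Apply \eqref{leaf} on the enclosed disc, with $h(U)=f$. Since $f\le P$ there, Lemma \ref{collapse} and \eqref{small} give
$$\int_t^{t+\delta/2}\!\!\int_{\{r\le\sigma\}}|df|_L^2\le C\Lambda e^{-\ve\Lambda/5}.$$
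The Green energy of $\mu$ in this disc is at most $C\Lambda$. So at some time in $[t,t+\delta/2]$ we have $\int f\,d\mu\le C\Lambda\delta^{-1/2}e^{-\ve\Lambda/10}\le1$. Since $P(t)\le U$ at that time, we get $\Lambda\le(1-\ve)\Lambda+1$. This is absurd, and the claim is proved.

Now let $h$ equal $1$ below $(1-2\ve)\Lambda$, equal $0$ above $(1-\ve)\Lambda$, and be linear in between. By \eqref{leaf} and Lemma \ref{geom},
$$\int_0^\infty\!\!\int_L|h'(U)|\,|dU+W|_L^2\,dt\le C\sqrt\Lambda .$$
Together with \eqref{small}, this gives a time $t'\in[t+\delta/2,t+\delta]$ at which
$$\int_{L'}|d(h(U))|_L^2\le\frac{C}{\delta\sqrt\Lambda}\le C\sqrt\Lambda .$$
At time $t'$ the function $h(U)$ vanishes somewhere on each of the circles in the claim. Hence the set of $\sigma$ for which it also takes the value $1$ on $\{r=\sigma\}$ has length at most $C\sqrt\Lambda\le\ve\Lambda$. On all the other circles we have $U(t')>(1-2\ve)\Lambda$ everywhere, and so $P(t+\delta)\ge\ve\Lambda$.
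\end{proof}

On the collapsed set $b$ is negligible, so $\beta$ is close to $-b_0$. This gives a sharp lower bound for
$$B(t)=\int_S(\beta+\ov\beta)^2=2\int_S\beta\wedge\ov\beta .$$

\begin{proposition}\label{lower}
Let $\mu$ be a probability measure on $X_0$ with $\pi_*\mu=\omega_E/(2\pi a)$. Suppose that its conditional measures on the leaves are supported in $\{r\le s\}$ and have Lebesgue density at most $N$. Then for all $t\ge0$ and $\ve,\delta\in(0,1]$,
$$\int P(t)\,d\mu\le(1+\ve)\frac a{A^2}B(t+\delta)+C_{\ve,N}\big(1+t+s+\delta^{-1}\big).$$
\end{proposition}
\begin{proof}
We may assume that $\ve$ is small. Consider a leaf whose conditional mean $\Lambda$ satisfies the hypothesis of Lemma \ref{spread}. On the set given by that lemma, at time $t+\delta$, Lemma \ref{collapse} gives $2b\wedge\ov b\le\Omega^2\le Ce^{-\ve\Lambda/4}dm$. By Lemma \ref{residue},
$$2\beta\wedge\ov\beta\ge(1-\ve)\frac{A^2}{2\pi^2a^2}\,dm$$
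on this set. So the leaf contributes at least $(1-7\ve)A^2\Lambda/(2\pi a^2)$ to the density of $B(t+\delta)$ with respect to $\omega_E$. We integrate over $E$, which has area $2\pi a$, and rename $\ve$.
\end{proof}

Applying this to the annuli $\{j\le r\le j+1\}$ and summing, we obtain
\begin{equation}\label{tail}
\int_{X_0}P(t)\,e^{-r/2}\,dm\le C\big(B(t+\delta)+1+t+\delta^{-1}\big).
\end{equation}

\section{Convergence of the flow}\label{secM}

Define
$$\mathfrak{m}(t)=\int_S\omega(t)\wedge\omega_0,\qquad\ov\omega=\int_0^t\omega(s)\,ds,\qquad\eta=\int_0^tW(s)\,ds .$$
By Lemma \ref{P} and the Cauchy-Schwarz inequality, for every tangent vector $\xi$,
\begin{equation}\label{eta}
\eta(\xi)^2\le P(t)\,\ov\omega(\xi,J\xi).
\end{equation}
Integrating \eqref{evol} in time gives
\begin{equation}\label{int}
\omega+\beta+\ov\beta=\omega_0-t\varrho-dd^c\!\int_0^tP\,ds-2\,dJ\eta .
\end{equation}
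We square this and integrate over $S$. Since $\int\varrho^2=-16\pi^2n$, we get
\begin{equation}\label{hodge}
\int_S\omega^2+B(t)=2\mathfrak{m}(t)-16\pi^2nt^2-\int_S\omega_0^2 .
\end{equation}
In particular $\mathfrak{m}\ge8\pi^2nt^2$ and $B\le2\mathfrak{m}$.

\begin{lemma}\label{cycle}
As $t\to\infty$, $\omega(t)/\mathfrak{m}(t)\to[D]/A$ as currents on $S$.
\end{lemma}
\begin{proof}
Any weak limit is positive. It is closed, because $d\omega=d\omega_0-d(\beta+\ov\beta)$ and $\|\beta\|_{L^2}=O(\sqrt{\mathfrak{m}})$. It is supported on $D$ by Theorem \ref{main2}. So it is a real divisor supported on $D$. By \eqref{int} it pairs to zero with every closed $(1,1)$-form, and so has intersection number zero with each component of $D$. Hence it is a multiple of $[D]$, and pairing with $\omega_0$ determines the multiple.
\end{proof}

To bound $\mathfrak{m}$ from above, we measure the area of discs that are transverse to $D$. Let $\Theta\ge0$ be a smooth area form on the $z$-plane with integral one. We take it to be rotationally symmetric about some point $z_*$, with compact support not containing $c_{-1}$. Let $\chi\ge0$ be a smooth compactly supported function on $\mathbb{R}$ with integral $1/a$. Define $\zeta$ by
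$$\zeta'(y)=\int_{y-a}^y\chi,\qquad\zeta=0\text{ near }-\infty .$$
Then $\zeta=1$ near $+\infty$ and $\sum_j\zeta'(y+ja)=1/a$. On $\mathbb{C}^*\times\mathbb{C}$ put
$$\mu=\frac1{2\pi}\zeta'(y)\,\omega_E\wedge\Theta,\qquad\ov c=\ov\omega(\partial_y,J\partial_y),$$
where $\partial_y$ is taken with $z$ and $\arg w$ fixed. The image of $\mu$ in $X_0$ satisfies the hypotheses of Proposition \ref{lower}. Since $\ov c\,\omega_E\wedge\Theta=\ov\omega\wedge\Theta$, Theorem \ref{main2} gives
\begin{equation}\label{cbar}
\int\ov c\,d\mu=(1+o(1))\frac na\,t^2 .
\end{equation}

\begin{lemma}\label{upper}
As $t\to\infty$, uniformly for $0<\delta\le1$,
$$(1+o(1))\frac{\mathfrak{m}(t)}A\le4\pi\int\sqrt{P\,\ov c}\;d\mu+Ct^{3/4}\big(B(t+\delta)+t+\delta^{-1}\big)^{1/2}.$$
\end{lemma}
\begin{proof}
Let $\lambda(z)$ solve $dd^c\lambda=\Theta$, with $\lambda=\frac1{2\pi}\log|z-z_*|$ for large $|z|$. Put
$$\Phi=\lambda-\lambda\circ F-\frac n{2\pi}y .$$
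For $y$ in a bounded set, $\Phi$ is a smooth function of $(w,1/z)$ near $z=\infty$ that vanishes at $z=\infty$. In particular $\Phi=O(e^{-r/2})$, and its Euclidean gradient along the leaves is $O(e^{-r})$.

Let $\gamma$ be the sum of all translates under $\langle F\rangle$ of
$$\zeta(y)\,\Theta-\chi(y)\,\Phi\,\omega_E .$$
The first term is smooth and compactly supported on $\tilde S$. The second term and all its derivatives are $O(e^{-\rho^2/C})$, by Lemma \ref{geom}. So $\gamma$ is a smooth $(1,1)$-form on $S$, and $\int_D\gamma=1$. We have $dd^c(\zeta\Theta)=(\chi(y)-\chi(y-a))\,\omega_E\wedge\Theta$. This has the same sum of translates as
$$\chi(y)\,\omega_E\wedge(\Theta-F^*\Theta)=dd^c(\chi\Phi\,\omega_E).$$
Hence $dd^c\gamma=0$, and Lemma \ref{cycle} and \eqref{int} give
$$(1+o(1))\frac{\mathfrak{m}}A=\int_S\omega\wedge\gamma=O(t)-2\int_SJ\eta\wedge d\gamma .$$

By \eqref{eta}, the term $\zeta'dy\wedge\Theta$ in $d\gamma$ contributes at most $4\pi\int\sqrt{P\ov c}\,d\mu$. The other term, $\chi\,d\Phi\wedge\omega_E$, involves only the restrictions of $\eta$ and $d\Phi$ to the leaves. By \eqref{eta} it contributes at most
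$$C\Big(\int_{X_0}Pe^{-r/2}dm\Big)^{1/2}\Big(\int_{X_0}e^{-r/2}\,\ov\omega\wedge\omega_E\Big)^{1/2}.$$
The first integral is bounded by \eqref{tail}, and the second is $O(t^{3/2})$ by Lemma \ref{mono}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We first show that $\mathfrak{m}=O(t^2)$. By Lemma \ref{upper}, \eqref{cbar} and Proposition \ref{lower}, for large $t$ and all $0<\delta\le1$,
$$\mathfrak{m}(t)^2\le Ct^2\big(\mathfrak{m}(t+\delta)+\delta^{-1}\big).$$
Given a large $t_0$, put $t_{j+1}=t_j+2^{-j}$ and $x_j=\mathfrak{m}(t_j)/t_0^2$. Then $x_j^2\le C(x_{j+1}+2^j)$. If $x_0$ exceeded a suitable constant, induction would give $x_j\ge4^jx_0$. This is impossible, since $\mathfrak{m}$ is bounded on $[t_0,t_0+2]$.

Now take $\delta=1$, and put
$$\hat{\mathfrak{m}}=\frac{\mathfrak{m}}{16\pi^2nt^2},\qquad\hat B=\frac B{16\pi^2nt^2},\qquad P_*=\frac{16\pi^2na}{A^2}.$$
We apply in turn Lemma \ref{upper}, the Cauchy-Schwarz inequality with \eqref{cbar}, Proposition \ref{lower} and \eqref{hodge}. Up to errors $o(1)$, we obtain
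\begin{equation}\label{chain}
\hat{\mathfrak{m}}(t)\le\frac{\int\sqrt{P\,\ov c}\,d\mu}{t^2\sqrt{P_*n/a}}\le\Big(\frac{\int P\,d\mu}{P_*t^2}\Big)^{1/2}\le\hat B(t+1)^{1/2}\le\big(2\hat{\mathfrak{m}}(t+1)-1\big)^{1/2}.
\end{equation}
Therefore
$$\hat{\mathfrak{m}}(t+1)\ge\hat{\mathfrak{m}}(t)+\tfrac12(\hat{\mathfrak{m}}(t)-1)^2-o(1).$$
Since $\hat{\mathfrak{m}}$ is bounded, this forces $\hat{\mathfrak{m}}\to1$. Indeed a value above $1+\ve$ at a late time would grow without bound, while a value below $1-\ve$ increases by a definite amount at each step. Thus every term in \eqref{chain} tends to $1$. With Lemma \ref{cycle} this proves (ii), and \eqref{hodge} shows that the volume is $o(t^2)$.

Next let $Y_t=\int_0^tP\,ds$. On compact subsets of $X$ we have, in $L^1$, the bounds $Y_t=O(t^3)$, $\omega=O(t)$ and $\eta=O(t^2)$. These follow from \eqref{tail}, Theorem \ref{main2} and \eqref{eta}. By the $(1,1)$ part of \eqref{int} and elliptic regularity, the family $Y_t/t^3$ is precompact in $L^1_{\rm loc}(X)$, and its limits are pluriharmonic and nonnegative. Such a function is constant on each leaf, and then on $E$. The constant is $P_*/3$, because $\int P\,d\mu\sim P_*t^2$. Since $P$ is increasing in time,
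$$\frac{Y_t-Y_{(1-\ve)t}}{\ve t}\le P(t)\le\frac{Y_{(1+\ve)t}-Y_t}{\ve t},$$
and it follows that $P/t^2\to P_*$ in $L^1_{\rm loc}(X)$. By Lemma \ref{collapse}, $\vp=O(t^{3/2})$ in $L^1_{\rm loc}(X)$. As $\ell=2\vp-P+C_0t$, this proves (iii).

Finally, $\sqrt P/t\to\sqrt{P_*}$ in $L^2(\mu)$, so \eqref{chain} gives $\int\sqrt{\ov c}\,d\mu\sim t\sqrt{n/a}$. Comparing with \eqref{cbar}, we see that $\sqrt{\ov c}/t\to\sqrt{n/a}$ in $L^2(\mu)$. Hence $2\ov c/t^2\to2n/a$ in $L^1(\mu)$. The component of $\ov\omega$ along the leaves is $O(t^{3/2})$ in $L^1_{\rm loc}$ by Lemma \ref{mono}, and so the mixed component is $O(t^{7/4})$. Letting $\chi$ and $\Theta$ vary, we obtain $2\ov\omega/t^2\to\omega_\infty$ in $L^1_{\rm loc}$ on the complement of the curve $\{z=c_{-1}\}$ in $\mathbb{C}^*\times\mathbb{C}$. By Theorem \ref{main2}, no weak limit of $\ov\omega/t^2$ charges this curve. This proves (i).
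\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By \eqref{elldot}, $\int_0^tR(x,s)\,ds\ge-\ell(x,t)$. By Theorem \ref{main} (iii), $-\ell/t^2\to P_*$ almost everywhere along some sequence of times. At such points $\limsup R(x,t)/t\ge2P_*$.
\end{proof}

\section{Further questions}\label{secQ}

\noindent
{\bf 1.} \ Does $\omega(t)/t$ itself converge on $X$? Our estimates do not exclude a nonconstant density that travels around $E$ at bounded speed and is flattened by the time average.

\medskip
\noindent
{\bf 2.} \ We have not determined the Gromov-Hausdorff limit of the whole surface. By Corollary \ref{cor}, the curvature at a generic base point is unbounded, so one should rescale before looking for a smooth pointed limit. It is natural to expect a steady soliton.

\medskip
\noindent
{\bf 3.} \ On Inoue-Hirzebruch and intermediate surfaces the rational curves have negative definite intersection matrix, and the canonical foliation is transversely hyperbolic. The identity \eqref{hodge} still holds. We expect the limits of $\omega(t)/t^2$ to be currents directed by the foliation, playing the role of the Poincar\'e form on Inoue surfaces.

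\begin{thebibliography}{99}
\bibitem{AC} Angella, D., Corr\^ea, M. {\em Chern-Ricci flow on Kato surfaces}, arXiv:2609.18579.
\bibitem{AT} Angella, D., Tosatti, V. {\em Leafwise flat forms on Inoue-Bombieri surfaces}, arXiv:2106.16141.
\bibitem{B} Buchdahl, N. {\em A Nakai-Moishezon criterion for non-K\"ahler surfaces}, Ann. Inst. Fourier {\bf 50} (2000), 1533--1538.
\bibitem{D} Dloussky, G. {\em Structure des surfaces de Kato}, M\'em. Soc. Math. France {\bf 14} (1984).
\bibitem{E} Enoki, I. {\em Surfaces of class $\mathrm{VII}_0$ with curves}, T\^ohoku Math. J. {\bf 33} (1981), 453--492.
\bibitem{FTWZ} Fang, S., Tosatti, V., Weinkove, B., Zheng, T. {\em Inoue surfaces and the Chern-Ricci flow}, J. Funct. Anal. {\bf 271} (2016), 3162--3185.
\bibitem{FSV} Fusi, E., Stanfield, J., Vezzoni, L. {\em Long-time existence of the pluriclosed flow on some fibrations}, arXiv:2606.23540.
\bibitem{GJS} Garcia-Fernandez, M., Jordan, J., Streets, J. {\em Non-K\"ahler Calabi-Yau geometry and pluriclosed flow}, J. Math. Pures Appl. {\bf 177} (2023), 329--367.
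\bibitem{G} Gill, M. {\em Convergence of the parabolic complex Monge-Amp\`ere equation on compact Hermitian manifolds}, Comm. Anal. Geom. {\bf 19} (2011), 277--303.
\bibitem{JS} Jordan, J., Streets, J. {\em On a Calabi-type estimate for pluriclosed flow}, Adv. Math. {\bf 366} (2020), 107097.
\bibitem{O} OpenAI, {\em Global spherical shells on minimal surfaces of Class VII}, preprint (2026), github.com/openai/math.
\bibitem{SeT} Sesum, N., Tian, G. {\em Bounding scalar curvature and diameter along the K\"ahler Ricci flow (after Perelman)}, J. Inst. Math. Jussieu {\bf 7} (2008), 575--587.
\bibitem{S1} Streets, J. {\em Pluriclosed flow, Born-Infeld geometry, and rigidity results for generalized K\"ahler manifolds}, Comm. Partial Differential Equations {\bf 41} (2016), 318--374.
\bibitem{S2} Streets, J. {\em Pluriclosed flow and the geometrization of complex surfaces}, in {\em Geometric Analysis}, Progr. Math. {\bf 333}, Birkh\"auser, 2020, 471--510.
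\bibitem{S3} Streets, J. {\em Scalar curvature, entropy, and generalized Ricci flow}, arXiv:2207.13197.
\bibitem{S4} Streets, J. {\em Pluriclosed flow on K\"ahler manifolds}, arXiv:2611.11614.
\bibitem{ST1} Streets, J., Tian, G. {\em A parabolic flow of pluriclosed metrics}, Int. Math. Res. Not. {\bf 2010}, no. 16, 3101--3133.
\bibitem{ST2} Streets, J., Tian, G. {\em Regularity results for pluriclosed flow}, Geom. Topol. {\bf 17} (2013), 2389--2429.
\bibitem{TW} Tosatti, V., Weinkove, B. {\em On the evolution of a Hermitian metric by its Chern-Ricci form}, J. Differential Geom. {\bf 99} (2015), 125--163.
\bibitem{T} Tso, K. {\em On an Aleksandrov-Bakel'man type maximum principle for second-order parabolic equations}, Comm. Partial Differential Equations {\bf 10} (1985), 543--553.
\end{thebibliography}
\end{document}
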